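# Discriminants of points in Hodge loci and unlikely intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in a one-parameter family of abelian varieties, the points where the Mumford–Tate group drops generate number fields with very little ramification. Unless the height of such a point is logarithmic in its degree, the point violates Vojta's conjectural inequality by a fixed proportion of its height. We deduce that the uniform $abc$ conjecture implies Habegger's weakly bounded height conjecture, the large Galois orbits conjecture for curves over $\overline{\mathbb Q}$, and the Zilber–Pink conjecture for all curves in Shimura varieties of abelian type. No degeneration is assumed, and the special subvarieties need not be of PEL type.

## 1. Introduction

Daw and Orr [DO23] showed that a large Galois orbits conjecture implies the Zilber–Pink conjecture for intersections of curves in $\mathcal A_g$ with special subvarieties of simple PEL type I or II. To obtain large Galois orbits, one needs an upper bound for the heights of the intersection points.

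In this paper we approach that bound through ramification. Our main theorem is an unconditional inequality for discriminants. Its applications to heights and to Zilber–Pink are conditional on the uniform $abc$ conjecture; we do not prove them unconditionally.

### 1.1. Discriminants of points in the Hodge locus

Let $C$ be a smooth geometrically connected curve over a number field $k\subset\mathbb C$, with smooth completion $\overline C$ and reduced boundary $D$, possibly empty. Let $\mathfrak A\to C$ be a principally polarised abelian scheme of relative dimension $g$, with fibres $A_s$ and generic Mumford–Tate group $\mathbf G$. The **Hodge locus** is the set of $s\in C(\overline{\mathbb Q})$ such that the Mumford–Tate group of $A_s$ is smaller than $\mathbf G$. It contains every point at which the fibre acquires extra endomorphisms.

Fix Weil heights $h\ge1$ and $h_\omega$ on $\overline C$, attached to an ample line bundle $\mathcal L$ and to $\omega=\Omega^1_{\overline C}(D)$. For an algebraic point $s\in C$ with $K=k(s)$, put
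$$d(s)=[K:\mathbb Q],\qquad \delta(s)=\frac{\log|\operatorname{disc}K|}{d(s)},\qquad n(s)=\frac1{d(s)}\sum_{\mathfrak p}\log\operatorname{Nm}\mathfrak p .$$
The sum is over the primes of $K$ at which $s$ meets $D$ in a fixed proper model of $\overline C$.

**Theorem 1.1.** *There are constants $c_1,c_2>0$ such that every point $s$ of the Hodge locus satisfies*
$$\delta(s)+n(s)\le h_\omega(s)-c_1h(s)+c_2\log 2d(s).$$

For comparison, the general bound for points of $\mathbb P^1$ is $\delta\le(2d-2)h+\log d$, in which the coefficient of the height grows with the degree. In the other direction, Vojta's conjecture predicts $\delta+n\ge h_\omega-\epsilon h-O(1)$.

### 1.2. Applications to heights and the Zilber–Pink conjecture

We use the $abc$ conjecture in the form given by Granville and Stark [GS00].

**Conjecture 1.2** (uniform $abc$). *For each $\epsilon>0$ there is $c_\epsilon$ such that, for every number field $K$ and every $\alpha\in K\setminus\{0,1\}$, the absolute logarithmic height of $\alpha$ is at most*
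$$\frac{1+\epsilon}{[K:\mathbb Q]}\Big(\log|\operatorname{disc}K|+\sum_{\alpha\equiv0,1,\infty\bmod\mathfrak p}\log\operatorname{Nm}\mathfrak p\Big)+c_\epsilon .$$

**Theorem 1.3.** *Assume Conjecture 1.2. Then there is $c>0$ such that every point $s$ of the Hodge locus satisfies*
$$h(s)\le c\log2d(s),\qquad |\operatorname{disc}\operatorname{End}(A_s)|\le c\,d(s)^c .$$

The second inequality contains the large Galois orbits conjectures [DO23, Conjectures 1.4 and 8.2] for curves over $\overline{\mathbb Q}$. The theorem also covers intersections with special subvarieties of codimension one, of which there may be infinitely many. In particular it gives the following bound, which Habegger [Hab10] conjectured, and proved when the two coordinates have different degrees.

**Corollary 1.4.** *Assume Conjecture 1.2. Let $V\subset Y(1)^2$ be an irreducible curve over $\overline{\mathbb Q}$ which is not a modular curve $Y_0(N)$. Then the points of $V\cap Y_0(N)$ have height $O_V(\log2N)$.*

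**Theorem 1.5.** *Assume Conjecture 1.2. Let $S$ be a connected Shimura variety of abelian type, for example $\mathcal A_g$ or $Y(1)^n$. Let $V\subset S$ be an irreducible complex curve contained in no proper special subvariety. Then only finitely many points of $V$ lie on special subvarieties of codimension at least $2$.*

### 1.3. Earlier work

Habegger and Pila [HP12] proved Zilber–Pink for asymmetric curves in $Y(1)^n$. Bhatta [Bha25] extended the parameter height bounds of [DO23] to types III and IV. Daw and Orr [DO-LGO] obtained large Galois orbits of PEL type for curves with multiplicative degeneration, using André's G-function method. The degeneration hypothesis has since been removed in the threefolds $\mathcal A_2$ [OAI26] and $Y(1)^3$ [Pap26]. Daw and Papas [DP26] derive cases in $\mathcal A_3$ from a Lang–Trotter conjecture.

The paper [ADEF26] records the case of curves in $Y(1)^4$ as open. Its bibliography also lists an OpenAI preprint of 11 December 2026, *Effective Zilber–Pink for mixed Shimura varieties*, which we have not seen. If that preprint proves what its title suggests, it supersedes Theorem 1.5. The Zilber–Pink conjecture itself makes no assertion about the codimension-one intersections covered by Theorems 1.1 and 1.3.

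The closest precedent for our argument is [GS00]. There the heights of singular moduli are bounded by combining $abc$ with the control of ramification given by class field theory. Theorem 1.1 replaces class field theory for arbitrary points of the Hodge locus. Our use of Belyi maps follows Elkies [Elk91] and van Frankenhuysen [vF02].

### 1.4. High-level proof strategy

A point $s$ of the Hodge locus carries a Hodge class which does not remain Hodge under parallel transport. The leading term of this failure is a non-zero vector
$$o(s)\in(\mathcal Q\otimes\omega^{\mu})_s,$$
where $\mu$ is bounded and $\mathcal Q$ is the dual of an ample bundle.

Suppose that $k(s)$ is ramified at a place $v$. Then the conjugates of $s$ under inertia lie in one residue disc. On that disc, the transported class is a power series with unramified coefficients, so the failure vanishes at all these conjugates. Hence $o(s)$ is nearly divisible by the $\mu$-th power of the different. The product formula turns this into Theorem 1.1, and the negativity of $\mathcal Q$ supplies the term $-c_1h(s)$.

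Parallel transport on residue discs is familiar from the G-function method (see [Pap26]). Here it compares $s$ with its own conjugates, and no base point is needed.

### 1.5. Remark on the hypothesis

We need some uniformity in the degree in Conjecture 1.2. If $c_\epsilon$ is weakened to $c_\epsilon[K:\mathbb Q]^{c_\epsilon}$, the same proofs bound $h(s)$ by a power of $d(s)$. The Galois orbits bound and Theorem 1.5 then still follow.

### 1.6. Outline of the paper

Section 2 chooses the Hodge class and bounds its denominator. Section 3 constructs $o(s)$, and section 4 proves its divisibility. Section 5 proves Theorem 1.1. Conjecture 1.2 is used only in section 6.

### 1.7. Notation

Implied constants and the letter $c$ depend only on the fixed data, never on $s$. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends the usual one on $\mathbb Q$, and $w_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. For a module or bundle $L$, we write $\mathsf T(L)=\operatorname{End}(\operatorname{End}L)$.

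## 2. The Mumford–Tate projector

In this section we attach to an abelian variety a Hodge class which detects its Mumford–Tate group. Constants in this section depend only on $g$.

Let $A$ be a principally polarised abelian variety of dimension $g$ over a number field $K\subset\mathbb C$, with $A[12]\subset A(K)$. Let $L=H_1(A,\mathbb Z)$. Let $\mathbf H$ be the Mumford–Tate group and $\mathfrak h\subset\operatorname{End}L_{\mathbb Q}$ its Lie algebra.

The Hodge inner product on $\operatorname{End}L_{\mathbb R}$ is $\operatorname{tr}(uu'^*)$, where $*$ is the adjoint for the positive form defined by the polarisation. The subspace $\mathfrak h_{\mathbb R}$ is stable under $*$. Hence its orthogonal complements for this inner product and for the trace form $\operatorname{tr}(uu')$ coincide.

Let $x_A\in\mathsf T(L_{\mathbb Q})$ be the orthogonal projector onto $\mathfrak h$. It is $\mathbf H$-invariant, so it is a Hodge class. Its Hodge norm is $\sqrt{\dim\mathfrak h}\le2g$. Let $\Delta(A)$ be the least positive integer such that $\Delta(A)x_A\in\mathsf T(L)$.

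**Lemma 2.1.** *The image of $\operatorname{Gal}(\overline K/K)$ in $\mathrm{GL}(L\otimes\mathbb Z_\ell)$ lies in $\mathbf H(\mathbb Q_\ell)$. The de Rham realisation of $x_A$ is defined over $K$, and each embedding $\sigma\colon K\to\mathbb C$ carries it to that of $x_{\sigma A}$.*

*Proof.* Hodge classes on abelian varieties are absolute Hodge [Del82]. So the Galois group acts through a finite quotient on the Hodge classes in each $(\operatorname{End}L)^{\otimes j}$. This action is trivial modulo $3$, hence trivial by Minkowski's lemma. Since $\mathbf H$ is the stabiliser of all these classes, and $x_A$ is determined by $\mathbf H$ and the trace form, the assertions follow. ∎

To bound $\Delta(A)$ we combine invariant theory with an integral form of Faltings's theorem, in the spirit of Richard and Yafaev [RY21].

**Lemma 2.2.** *There is an integer $n_0\ge1$, depending only on $g$, such that $n_0\operatorname{tr}(x_A(\gamma)\gamma')\in\mathbb Z_\ell$ for all primes $\ell$ and all $\gamma,\gamma'\in\mathbf H(\mathbb Q_\ell)\cap\mathrm{GL}(L\otimes\mathbb Z_\ell)$.*

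*Proof.* Work over $\overline{\mathbb Q}$. The group $\mathrm{GL}_{2g}$ has finitely many conjugacy classes of connected semisimple subgroups. The group $\mathbf H$ is generated by $\mathbf H^{\rm der}$ and by cocharacters with weights $0$ and $1$. After conjugation, these cocharacters lie in a fixed maximal torus of the normaliser of $\mathbf H^{\rm der}$. So $\mathbf H$ belongs to one of finitely many conjugacy classes, and we may treat one class at a time.

By Vinberg's theorem [Vin96], the morphism $\mathbf H^2/\!/\mathbf H\to\mathrm{GL}_{2g}^2/\!/\mathrm{GL}_{2g}$ between quotients by simultaneous conjugation is finite. The function $\operatorname{tr}(x_A(\gamma)\gamma')$ on $\mathbf H^2$ is invariant. It is therefore integral over the $\overline{\mathbb Q}$-algebra generated by traces of words in $\gamma^{\pm1},\gamma'^{\pm1}$.

Clearing denominators, a fixed multiple of this function is integral over the ring generated by those traces. For $\gamma,\gamma'$ as in the statement, the traces lie in $\mathbb Z_\ell$. ∎

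Put $m(A)=[K:\mathbb Q]\max(1,h_F(A))$, where $h_F$ is the Faltings height. We quote two estimates.

- **(E1)** $|\operatorname{disc}\operatorname{End}(A)|\ll m(A)^c$, where the discriminant is taken for the trace of the regular representation [MW94], [DO22, Theorem 6.6].
- **(E2)** If $B$ is $K$-isogenous to $A^{2g}$, there is a $K$-isogeny $B\to A^{2g}$ of degree $\ll m(A)^c$ [GR14, Théorème 1.4].

**Proposition 2.3.** $\Delta(A)\ll m(A)^c$.

*Proof.* Let $\mathcal O=\operatorname{End}(A)$, let $a=|\operatorname{disc}\mathcal O|$, and let $\Lambda$ be the commutant of $\mathcal O$ in $\operatorname{End}L$. Choose a basis $(e_i)$ of $\mathcal O$, with dual basis $(e_i^\vee)$ for the regular trace form. Then $\sum e_i\otimes e_i^\vee$ is the symmetric separability idempotent of $\mathcal O_{\mathbb Q}$. Thus
$$\Pi(u)=\sum_i e_iue_i^\vee$$
is the trace-orthogonal projector onto $\Lambda_{\mathbb Q}$, and $a\Pi(\operatorname{End}L)\subset\Lambda$.

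Using a basis of $L$, identify $A^{2g}[j]$ with $\operatorname{End}(L)/j$. Let $W_j$ be the additive subgroup generated by the image of the Galois group. It is Galois stable and contains the identity.

Apply (E2) to $A^{2g}/W_j$. We obtain an endomorphism of $A^{2g}$ whose kernel contains $W_j$ with index $b_j\ll m(A)^c$. This endomorphism is a matrix over $\mathcal O$, so its kernel is stable under $\Lambda$. Hence the image of $b_j\Lambda$ lies in $W_j$.

As $j$ runs through the factorials, some value $b$ of $b_j$ occurs infinitely often. It follows that, for every $\ell$, the $\mathbb Z_\ell$-span of the Galois image contains $b\Lambda$.

Since $\mathfrak h\subset\Lambda_{\mathbb Q}$, we have $\operatorname{tr}(x_A(u)u')=\operatorname{tr}(x_A(\Pi u)\Pi u')$. For $u,u'\in\operatorname{End}L$, Lemmas 2.1 and 2.2 show that this number lies in $(n_0a^2b^2)^{-1}\mathbb Z$. The trace form on $\operatorname{End}L$ is unimodular, so $\Delta(A)$ divides $n_0a^2b^2$. Now use (E1). ∎

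## 3. The obstruction vector

In this section we construct $o(s)$ and establish the estimates for it which come from complex geometry.

### 3.1. Level structure and norms

To prove Theorem 1.1, we may enlarge $k$ and replace $C$ by a finite étale cover. Indeed, $\omega$ pulls back to the corresponding bundle on the cover, and $d(s)$ changes by a bounded factor. Moreover $\delta+n$ does not decrease, up to $O(1)$, because ramification index $e$ contributes at least $e-1$ to the exponent of the different.

We therefore assume that $\mathfrak A$ has a full level-$12$ structure. Then the monodromy around $D$ is unipotent, and each $A_s$ is semistable over $k(s)$.

Let $\mathbb V$ be the variation of Hodge structures of weight $0$ with fibres $\mathsf T(H_1(A_s,\mathbb Z))$. Let $(\mathcal V,\nabla,\mathrm{Fil})$ be the canonical extension to $\overline C$ of its de Rham bundle. For $s$ in the Hodge locus, put
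$$\Delta_s=\Delta(A_s),\qquad y_s=\Delta_sx_{A_s}.$$
We use the same symbol for all realisations of $y_s$. Since $h_F(A_s)\ll h(s)$, Proposition 2.3 gives
$$\Delta_s\ll(d(s)h(s))^c.\tag{3.1}$$

We give each vector bundle on $\overline C$ norms $\|\cdot\|_v$ by choosing an integral model and continuous hermitian metrics. Other choices change the norms by bounded factors, equal to $1$ above all but finitely many primes.

### 3.2. A negative quotient

Let $\mathcal Q$ be the quotient of $\mathcal V/\mathrm{Fil}^0$ by the part of its Harder–Narasimhan filtration with slopes $\ge0$. Let $q\colon\mathcal V\to\mathcal Q$ be the projection. Both are defined over $k$. All slopes of $\mathcal Q^\vee$ are positive, so $\mathcal Q^\vee$ is ample [Har71].

**Lemma 3.1.** *Let $F$ be a horizontal section of $\mathcal V$ near $s\in C(\mathbb C)$, with $F(s)\in\mathrm{Fil}^0$. If $qF$ vanishes identically, then $F$ is a section of $\mathrm{Fil}^0$.*

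*Proof.* By [Del87, Proposition 1.13], $\mathbb V_{\mathbb C}$ is a direct sum of polarised complex variations with irreducible monodromy. The formation of $\mathcal Q$ commutes with direct sums. So we may work in one summand $\mathcal V_i$, and assume that $F\ne0$ and $\mathrm{Fil}^0\mathcal V_i\neq\mathcal V_i$.

The subbundle $\mathrm{Fil}^0\mathcal V_i$ is non-zero, because it contains $F(s)$. By irreducibility it is not horizontal. By Griffiths's curvature formula, which applies to canonical extensions [Pet84], its degree is the integral of the squared norm of the Higgs field $\mathrm{Gr}^0\to\mathrm{Gr}^{-1}\otimes\omega$. This degree is therefore positive. As $\deg\mathcal V_i=0$, we get $\mathcal Q_i\ne0$.

If $qF=0$, then $q$ also kills every analytic continuation of $F$. These span $\mathcal V_i$, which contradicts $\mathcal Q_i\ne0$. ∎

For $s$ in the Hodge locus, let $F_s$ be the formal horizontal section with $F_s(s)=y_s$. It is defined over $k(s)$.

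**Lemma 3.2.** *There is a constant $\mu_0$ such that the order of vanishing $\mu=\mu(s)$ of $qF_s$ at $s$ satisfies $1\le\mu\le\mu_0$.*

*Proof.* We have $\mu\ge1$ because $y_s\in\mathrm{Fil}^0$.

Suppose that $\mu=\infty$. By Lemma 3.1, $y_s$ remains a Hodge class at nearby points, so it is fixed by $\mathbf G$. Then the Mumford–Tate group $\mathbf H_s$ of $A_s$ is normal in $\mathbf G$. Nearby Hodge structures are $\mathbf G(\mathbb R)$-conjugate to the one at $s$, so they all factor through $\mathbf H_s$. This gives $\mathbf H_s=\mathbf G$, a contradiction.

Finally, in the total space of $\mathcal V|_C$, consider the vectors whose horizontal extension $F$ has $qF$ vanishing to order at least $j$. These form a decreasing sequence of Zariski closed sets, which stabilises. So the finite orders are bounded. ∎

Define $o(s)\in(\mathcal Q\otimes\omega^\mu)_s$ to be the leading term of $qF_s$. It is non-zero and defined over $k(s)$.

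Near any point of $\overline C$, trivialise $\mathcal V$ and $\mathcal Q$ and choose a generator $\partial$ of $\omega^\vee$. For horizontal $F$ we have $\partial^\mu(qF)/\mu!=B_\mu F$, where $B_\mu$ is a matrix of regular functions. Thus $o(s)=B_\mu(s)y_s$. Using finitely many such charts, we obtain
$$\|o(s)\|_v\le c_v\|y_s\|_v.\tag{3.2}$$
Here and below, $c_v$ depends only on the place of $\mathbb Q$ under $v$, and equals $1$ for almost all such places.

### 3.3. Global and archimedean estimates

**Lemma 3.3.** *There is $c_3>0$ such that*
$$-\sum_vw_v\log\|o(s)\|_v\le\mu h_\omega(s)-c_3h(s)+O(1).$$

*Proof.* Choose $m$ such that $\operatorname{Sym}^m(\mathcal Q^\vee)\otimes\mathcal L^{-1}$ is globally generated, and fix generating sections. One of them takes a non-zero value on $o(s)$. This value lies in $(\omega^{m\mu}\otimes\mathcal L^{-1})_s$ and has norm at most $c_v\|o(s)\|_v^m$ at each place. The weighted sum of the negative logarithms of its norms is $m\mu h_\omega(s)-h(s)+O(1)$. Take $c_3=1/m$. ∎

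For $v\mid\infty$, put $\lambda_v(s)=\max(1,-\log\operatorname{dist}_v(s,D))$, or $1$ if $D$ is empty. Since $D$ is effective,
$$\sum_{v\mid\infty}w_v\lambda_v(s)\ll h(s).\tag{3.3}$$

**Lemma 3.4.** $\sum_{v\mid\infty}w_v\log\|o(s)\|_v\le\log\Delta_s+O(\log2h(s))$.

*Proof.* By Lemma 2.1, $y_s$ has Hodge norm at most $2g\Delta_s$ at every archimedean place. Schmid's norm estimates [Sch73] then give $\|y_s\|_v\ll\Delta_s\lambda_v(s)^c$. Apply (3.2), (3.3) and concavity of the logarithm. ∎

## 4. Divisibility by the different

In this section we estimate $o(s)$ at a finite place $v$ of $K=k(s)$, above a prime $p$.

Let $W=W(\overline{\mathbb F}_p)$, and let $E$ be the completion of the maximal unramified extension of $K_v$. Let $e=[E:W[1/p]]$, let $\pi$ be a uniformiser of $E$, and let $\mathfrak d_v$ be the different of $K_v/\mathbb Q_p$. We write $|\cdot|$ for $|\cdot|_v$.

### 4.1. Inputs from $p$-adic Hodge theory

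Let $\mathcal S$ be the $p$-adically completed divided power envelope of $W[u]\to\mathcal O_E$, $u\mapsto\pi$. Its elements have the form
$$\sum_i a_i\frac{u^i}{\lfloor i/e\rfloor!},\qquad a_i\in W.\tag{4.1}$$
For a $p$-divisible group, $\mathbb D$ denotes the dual of its contravariant Dieudonné crystal. We use three known results.

**(P1)** [Bla94] The $p$-adic comparison isomorphism for $A_s$ carries the $p$-adic realisation of a Hodge class to its de Rham realisation.

**(P2)** [Kis10, §§1.2–1.5], [KMP16, §2] Let $\mathcal G$ be a $p$-divisible group over $\mathcal O_E$, and let $y\in\mathsf T(T_p\mathcal G)$ be Galois invariant. Then there is a horizontal element $\tilde y\in\mathsf T(\mathbb D(\mathcal S))$ whose image in $\mathsf T(\mathbb D(\mathcal O_E))$ is the de Rham realisation of $y$. It is obtained by applying the Breuil–Kisin tensor functor to $y$. No condition on $e$ or on the stabiliser of $y$ is needed.

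**(P3)** [FC90, III and VI], [Ray94], [MP19, §1 and Appendix A] Let $(R,t)$ be $(\mathcal O_E,\pi)$ or $(W[[t]],t)$. Let $B$ be a semiabelian scheme over $R$ which is principally polarised abelian over $R[1/t]$. Then $B$ is uniformised by a 1-motive with period map $\iota_0t^\nu$. Here $M_0=[Y\xrightarrow{\iota_0}\tilde G]$ is a 1-motive over $R$, and $\nu$ maps $Y$ to the cocharacter group of the torus of $\tilde G$. Moreover:

1. The logarithmic de Rham homology of $B$, that is, the pullback of the canonical extension on the Faltings–Chai compactification, is $\mathbb D(R)$ for the group $M_0[p^\infty]$.
2. The map $\nu$ induces a nilpotent endomorphism $N$ of $\mathbb D(R)$. For $R=W[[t]]$, it is horizontal for the connection $\nabla_0$ of the crystal, and the Gauss–Manin connection is $\nabla_0+N\,dt/t$.
3. At an $\mathcal O_E$-point where $t$ takes a value $t_0\neq0$, a compatible system $t_0^\flat$ of $p$-power roots identifies the $\mathbb Z_p$-modules $T_pB$ and $T_pM_0$. The two comparison isomorphisms then differ by $\exp(\pm\tau N)$, where $\tau=\log([t_0^\flat]/t_0)\in B_{\rm dR}$.

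Items 2 and 3 express the decomposition of the uniformising 1-motive as the Baer sum of $M_0$ and a Kummer 1-motive. If $B$ is abelian over $R$, then $M_0=B$ and $N=0$.

**Lemma 4.1.** *Suppose that the specialisation of $B$ in (P3) is $A_s\otimes E$. Then $N$ kills the de Rham class $y_s$. The $p$-adic class $y_s$, viewed in $\mathsf T(T_pM_0)$, is Galois invariant and has the same de Rham realisation for $M_0$ as for $A_s$.*

*Proof.* By (P1) and (P3), the comparison isomorphism for $M_0$ sends the $p$-adic class to $\exp(\mp\tau N)y_s$. The coordinates of this vector lie in $E\otimes_{W[1/p]}B_{\rm cris}$, since $T_pM_0$ is crystalline. But $\tau$ is transcendental over that ring, because $|t_0|<1$. Hence $Ny_s=0$, and the vector equals the $E$-rational class $y_s$. Equivariance of the comparison isomorphism gives the Galois invariance. ∎

**Proposition 4.2.** *At every finite place, $\|o(s)\|_v\le c_v$.*

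*Proof.* Take $R=\mathcal O_E$. Lemma 4.1 and (P2) show that $y_s$ is integral for the lattice $\mathbb D(\mathcal O_E)$. These lattices are pulled back from a vector bundle on the Faltings–Chai compactification over $\mathbb Z$. So their norms agree with our chosen norms up to factors $c_v$. Apply (3.2). ∎

### 4.2. Horizontal sections on a residue disc

Fix a finite set of primes $\mathcal P$, containing $2$ and $3$, outside which the following conditions hold:

- $k$ is unramified, $\overline C$ has a smooth proper model, and $D$ is étale;
- $\mathfrak A$ extends to a semiabelian scheme which is abelian away from $D$;
- $\mathcal V$ extends as in (P3), and $\mathcal Q$ and $q$ extend;
- the norms are defined by these extensions, and $c_v=1$ in Proposition 4.2.

Suppose that $p\notin\mathcal P$. Put $\kappa_v=1$ if $s$ meets $D$ at $v$, and $\kappa_v=0$ otherwise. Over $W$, the completed local ring of the model at the reduction of $s$ is $R=W[[t]]$. If $\kappa_v=1$, choose $t$ to be an equation for $D$. Then $dt/t^{\kappa_v}$ generates $\omega$.

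Put $t_0=t(s)$. Since $K=k(s)$ and $k$ is unramified at $p$, we have
$$E=W[1/p](t_0).\tag{4.2}$$

**Lemma 4.3.** *Suppose that $t_0\ne0$, and let $\rho=|t_0|^{1/(p-1)}$. In an $R$-basis of $\mathcal V$, there is a horizontal series $F=\sum F_it^i$ with coefficients over $W[1/p]$ such that $\|F_i\|\le\rho^{-i}$ for all $i$ and $F(t_0)=y_s$.*

*Proof.* Apply (P3) over $R$. By Lemma 4.1 and (P2), the class $y_s$ lifts to a horizontal element $\tilde y\in\mathsf T(\mathbb D(\mathcal S))$.

Write $t_0=f(\pi)$, where $f=u^jf_1$ with $f_1\in W[u]$ and $f_1(0)\in W^\times$. The homomorphism $R\to\mathcal S$, $t\mapsto f(u)$, lifts the point $s$. The crystal property therefore identifies $\mathsf T(\mathbb D(\mathcal S))$ with the pullback of $(\mathcal V\otimes R,\nabla_0)$.

Let $F$ be the $\nabla_0$-horizontal series over $W[1/p]$ with $F(0)=\tilde y(0)$. Then $F(f(u))=\tilde y$, because both sides are horizontal and have the same constant term.

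By (4.1), the coefficient of $u^{ji}$ in $\tilde y$ has norm at most $|\pi|^{-ji/(p-1)}=\rho^{-i}$. This coefficient is $f_1(0)^iF_i$ plus a $W$-linear combination of $F_0,\dots,F_{i-1}$. Induction gives $\|F_i\|\le\rho^{-i}$. As $|t_0|<\rho$, the series converges at $t_0$, and $F(t_0)=\tilde y(\pi)=y_s$.

Finally, $NF$ is $\nabla_0$-horizontal and vanishes at $t_0$ by Lemma 4.1. So $NF=0$, and $F$ is horizontal for $\nabla$. ∎

The next proposition is the main local estimate. It is uniform in $e$ and allows wild ramification.

**Proposition 4.4.** *If $p\notin\mathcal P$, then*
$$\|o(s)\|_v\le|\mathfrak d_v\pi^{\kappa_v}|^{\mu\left(1-\frac2{p-1}\right)}.$$

*Proof.* If $e=1$ and $\kappa_v=0$, this is Proposition 4.2. Otherwise $t_0\ne0$, and we take $F$ as in Lemma 4.3. Its Taylor expansion at $t_0$ is $F_s$.

Let $P\in W[t]$ be the minimal polynomial of $t_0$. By (4.2) it has degree $e$, and all its roots have absolute value $|t_0|$.

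Let $\phi$ be a coordinate of $qF$. It vanishes to order at least $\mu$ at $t_0$. Its coefficients lie in $W[1/p]$, so it does the same at every root of $P$. Hence $\phi=P^\mu\psi$, with $\psi$ analytic on $|t|<\rho$.

For $|t_0|<r<\rho$, the Gauss norms at radius $r$ satisfy $|\phi|_r\le1$ and $|P|_r=r^e$. Gauss norms are multiplicative, so letting $r\to\rho$ gives $|\psi(t_0)|\le\rho^{-e\mu}$.

The coefficient of $(t-t_0)^\mu$ in $\phi$ is $P'(t_0)^\mu\psi(t_0)$. Passing to the generator $dt/t^{\kappa_v}$ of $\omega$, we find
$$\|o(s)\|_v\le\big(\theta\,|t_0|^{-e/(p-1)}\big)^\mu,\qquad\text{where }\theta=|P'(t_0)\,t_0^{\kappa_v}|.$$

Since $e\ge2$ or $\kappa_v=1$, we have $\theta\le|t_0|^{e-1+\kappa_v}\le|t_0|^{e/2}$. Therefore
$$\|o(s)\|_v\le\theta^{\mu(1-2/(p-1))}.$$
The different divides $P'(t_0)$, because $t_0$ is an integral generator of $E$. Thus $\theta\le|\mathfrak d_v\pi^{\kappa_v}|$. ∎

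## 5. Proof of Theorem 1.1

We now add up the local estimates. Choose $c_4>0$ with $h_\omega\le c_4h$, and put
$$\eta=\min\Big(\frac12,\frac{c_3}{4c_4\mu_0}\Big).$$
Enlarge $\mathcal P$ so that $2/(p-1)\le\eta$ for all $p\notin\mathcal P$.

Define $\kappa_v$ at every finite place using the model of section 1.1, and let $\pi_v$ be a uniformiser at $v$. Then
$$\delta(s)+n(s)=-\sum_{v\nmid\infty}w_v\log|\mathfrak d_v\pi_v^{\kappa_v}|_v .$$
The standard bound for the different gives $-\log|\mathfrak d_v\pi_v|_v\le\log p+\log d(s)$. So the places above $\mathcal P$ contribute $O(\log2d(s))$ to this sum.

Apply Proposition 4.2 above $\mathcal P$ and Proposition 4.4 elsewhere. Omitting $s$ from the notation, we get
$$\mu(1-\eta)(\delta+n)\le-\sum_{v\nmid\infty}w_v\log\|o\|_v+O(\log2d).$$
Lemmas 3.3 and 3.4, together with (3.1), now give
$$(1-\eta)(\delta+n)\le h_\omega-\frac{c_3}{\mu_0}h+O(\log2d+\log2h).$$

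In particular $\delta+n\le2c_4h+O(\log2d+\log2h)$. Adding $\eta$ times this inequality to the previous one, we obtain
$$\delta+n\le h_\omega-\frac{c_3}{2\mu_0}h+O(\log2d+\log2h).$$
The term $O(\log2h)$ is at most $c_3h/4\mu_0+O(1)$. This proves the theorem with $c_1=c_3/4\mu_0$. ∎

## 6. Application to the Zilber–Pink conjecture

In this section we assume Conjecture 1.2 and prove the results of section 1.2. Passing to a finite cover of an open subset of a curve changes degrees and heights by bounded factors, and loses finitely many points. We may therefore keep the level structure of section 3.1.

### 6.1. Proof of Theorem 1.3 and Corollary 1.4

After enlarging $k$, Belyi's theorem gives a finite map $\beta\colon\overline C\to\mathbb P^1$ which is unramified outside $\{0,1,\infty\}$ and sends $D$ into that set. Write the reduced preimage of $\{0,1,\infty\}$ as $D+D'$. By Riemann–Hurwitz, $\omega(D')\cong\beta^*\mathcal O(1)$. Hence the height $h_\beta(s)$ of $\beta(s)$ satisfies
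$$h_\beta=h_\omega+h_{D'}+O(1).$$

Let $s$ be a point of the Hodge locus outside the finite set $D'$. Away from finitely many rational primes, $\beta(s)$ reduces to $0$, $1$ or $\infty$ only where $s$ meets $D$ or $D'$. So the normalised sum over primes in Conjecture 1.2 is at most $n(s)+h_{D'}(s)+O(1)$. Conjecture 1.2 and Theorem 1.1 yield
$$h_\beta\le(1+\epsilon)(\delta+n+h_{D'})+O_\epsilon(1)\le(1+\epsilon)(h_\beta-c_1h+c_2\log2d)+O_\epsilon(1).$$
Since $h_\beta\ll h$, a sufficiently small fixed $\epsilon$ gives $h\ll\log2d$. The bound for $\operatorname{disc}\operatorname{End}(A_s)$ follows from (E1). This proves Theorem 1.3.

For Corollary 1.4, use the product of the two elliptic schemes given by the coordinates of $V$. They are not generically isogenous, so the points of $V\cap Y_0(N)$ lie in the Hodge locus. By Bézout's theorem, these points have degree $O(N^2)$. ∎

### 6.2. Proof of Theorem 1.5

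We use the Pila–Zannier method in the form developed in [HP16], [DR18] and [DO23]. The parameters are the projectors $x_{A_s}$.

**Reductions.** The statement is unchanged by finite Shimura coverings, so it depends only on the adjoint datum. By [ADEF26, Theorem 1.2], it holds for $V$ if it holds for those projections of $V$ to products of simple factors which are defined over $\overline{\mathbb Q}$. We may thus assume that $V$ is defined over a number field.

Since $S$ is of abelian type, we may replace it by a Shimura variety of Hodge type with the same adjoint datum. We obtain a family $\mathfrak A\to C$ as above, with $\dim S=\dim\mathfrak g^{-1,1}$, where $\mathfrak g=\operatorname{Lie}\mathbf G$. The smallest special subvariety through $s$ has dimension $\dim\mathfrak h_s^{-1,1}$. So we must prove finiteness of
$$\Sigma=\{s\in C(\mathbb C):\dim\mathfrak g^{-1,1}-\dim\mathfrak h_s^{-1,1}\ge2\}.$$

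The points of $\Sigma$ are algebraic, because special subvarieties are defined over $\overline{\mathbb Q}$. The set $\Sigma$ is stable under $\operatorname{Gal}(\overline{\mathbb Q}/k)$ by Lemma 2.1. By Theorem 1.3 and Northcott's theorem, it suffices to bound $d(s)$ on $\Sigma$.

**Parameter heights.** Cover $C(\mathbb C)$ by finitely many discs and sectors $U$, and choose a flat trivialisation of integral homology on each. By [Sch73], we may arrange two things. The period map $z$ on $U$ is definable in $\mathbb R_{\rm an,exp}$. The Hodge norm and the flat Euclidean norm differ by a factor $O(\lambda_v^c)$.

Let $s\in\Sigma$ have degree $d$, and let $s'\in U$ be a conjugate of $s$. By (3.3), $\lambda_v(s')\ll dh(s)$. The rational vector $x_{A_{s'}}$ has bounded Hodge norm, and its denominator is bounded by (3.1). Using Theorem 1.3, we conclude that its multiplicative height is $O(d^c)$.

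**An incidence variety.** Fix $U$, and let $\mathsf V$ be the common fibre of $\mathbb V$ over $U$. Let $\mathbf G'$ be the connected algebraic monodromy group, with Lie algebra $\mathfrak g'$. By André's normality theorem and the theorem of the fixed part [And92], $\mathbf G'$ is normal in $\mathbf G$, and the Hodge structure induced on $\mathbf G/\mathbf G'$ is constant.

This has two consequences. First, $\mathfrak g=\mathfrak g'+\mathfrak h_s$ for every $s\in U$. Second, $z(U)$ lies in a single $\mathbf G'(\mathbb C)$-orbit $\check Y$ in the compact dual. The Zariski closure of $z(U)$ is monodromy invariant, so it equals $\check Y$.

Let $I\subset\mathsf V_{\mathbb C}\times\check Y$ be the set of pairs $(y,\mathrm{Fil})$ such that $y\in\mathrm{Fil}^0$ and the map
$$\mathfrak g'_{\mathbb C}\to\mathsf V_{\mathbb C}/\mathrm{Fil}^0,\qquad\xi\mapsto\xi\cdot y,\tag{6.1}$$
has rank at least $2$. This set is locally closed for the Zariski topology. Up to sign, (6.1) is the derivative along $\check Y$ of the condition $y\in\mathrm{Fil}^0$. So every fibre of $I\to\mathsf V_{\mathbb C}$ has codimension at least $2$ in $\check Y$.

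We claim that $(x_{A_s},z(s))\in I$ for $s\in\Sigma\cap U$. Suppose that $\xi\in\mathfrak g^{-1,1}$ and $\xi\cdot x_{A_s}\in\mathrm{Fil}^0$. This vector has type $(-1,1)$, so it is zero. Thus $\xi$ normalises $\mathfrak h_{s,\mathbb C}$. Taking the bracket with the derivative of the Hodge cocharacter, which lies in $\mathfrak h_{s,\mathbb C}$, shows that $\xi\in\mathfrak h_s^{-1,1}$.

Since $\mathfrak g^{-1,1}=\mathfrak g'^{-1,1}+\mathfrak h_s^{-1,1}$, the rank of (6.1) is at least $\dim\mathfrak g^{-1,1}-\dim\mathfrak h_s^{-1,1}\ge2$. This proves the claim.

**Counting.** Consider the definable set
$$Z_U=\{(y,s)\in\mathsf V_{\mathbb R}\times U:(y,z(s))\in I\}.$$
The theorem of Habegger and Pila [HP16, Corollary 7.2] gives, for each $\epsilon>0$, a constant $c(\epsilon)$ with the following property. Suppose that the points of $Z_U$ whose first coordinate is rational of height at most $T$ have more than $c(\epsilon)T^\epsilon$ distinct second coordinates. Then $Z_U$ contains a continuous definable path whose first coordinate is semialgebraic and whose second is non-constant.

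Suppose that $d$ is unbounded on $\Sigma$. A point of degree $d$ has $\gg d$ conjugates in some $U$, and their parameters have height $O(d^c)$. Taking $\epsilon<1/c$, we obtain such a path in some $Z_U$.

The first coordinate of the path lies in a complex algebraic set $B\subset\mathsf V_{\mathbb C}$ of dimension at most $1$. The part of $I$ above $B$ has dimension at most $\dim\check Y-1$. Its projection therefore lies in a proper Zariski closed subset of $\check Y$. This subset contains $z(s)$ for uncountably many $s\in U$, hence for all $s\in U$. That contradicts the Zariski density of $z(U)$ in $\check Y$.

Thus $d$ is bounded on $\Sigma$, and $\Sigma$ is finite. ∎
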